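\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exam}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Tensor powers and the entanglement cost of multipartite quantum channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the entanglement that distant parties must spend in order to implement many copies of a quantum channel by local operations and classical communication (LOCC). We prove that the asymptotic cost is zero if and only if the channel is a limit of LOCC channels. This holds for any number of parties and rounds, and even if an unlimited amount of entanglement may be borrowed. Below a positive rate, the fidelity of every simulation decays exponentially. The method is a conditioned form of the compression to one tensor factor by which Haagerup and Musat disproved the asymptotic quantum Birkhoff conjecture. As applications, we show that every product basis exhibiting nonlocality without entanglement has a positive entanglement cost per measurement, and that catalysts do not enlarge the closure of the set of LOCC channels.
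\end{abstract}

\maketitle

\section{Introduction}

In their work on nonlocality without entanglement, Bennett et al.\ \cite{Ben} found a basis of nine product vectors in $\mathbb C^3\otimes\mathbb C^3$ which two separated parties cannot distinguish by local operations and classical communication. The measurement in this basis creates no entanglement, and yet some entanglement, or some quantum communication, is needed to carry it out. They gave upper bounds for the amount required, allowing many measurements to be processed jointly. Whether the amount per measurement stays bounded away from zero is a special case of a question about arbitrary channels, which we now formulate.

All Hilbert spaces are finite dimensional, logarithms are natural, and a channel is a completely positive trace-preserving map. There are $k\geq2$ parties. Party $q$ has an input space $A_q$ of dimension $d_q$ and an output space $B_q$.

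\begin{defi}\label{def:locc}
An \emph{LOCC protocol} consists of finitely many rounds. In round $t$ a prescribed party $p(t)$ applies to its own system an instrument with finitely many outcomes, chosen according to the earlier messages, and broadcasts the outcome. At the end each party applies a local channel depending on all the messages. The resulting channel is called an \emph{LOCC channel}.
\end{defi}

Let $R_q$ be a copy of $A_q$, called its reference, and let $\pi_q=1/d_q$ be the maximally mixed state on $R_q$. The \emph{Choi state} $J(T)$ of a channel $T$ from $\bigotimes_qA_q$ to $\bigotimes_qB_q$ is the state on $H=\bigotimes_q(R_q\otimes B_q)$ obtained by applying $T$ when each $A_q$ is maximally entangled with $R_q$. We write $\cL_n$ for the set of Choi states on $H^{\otimes n}$ of LOCC channels in which party $q$ has input $A_q^{\otimes n}$ and output $B_q^{\otimes n}$. For a state $\beta$ on $H$ and a channel $T$, set
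\[
d(\beta)=\inf_{J\in\cL_1}\|\beta-J\|_1,\qquad d(T)=d(J(T)).
\]
Thus $d(T)=0$ precisely when $T$ is a limit of LOCC channels.

\begin{defi}\label{def:cost}
Let $\Phi$ denote the state of a Bell pair. An \emph{$(n,e,b)$-protocol} is an LOCC protocol which acts on $n$ inputs and on $b+e$ Bell pairs, each shared by two of the parties. It produces $n$ outputs and $b$ pairs of qubits, located where the first $b$ Bell pairs were. Its \emph{error} as a simulation of $T$ is the diamond norm distance from the channel it implements to $\rho\mapsto T^{\otimes n}(\rho)\otimes\Phi^{\otimes b}$. The \emph{entanglement cost} $E_C(T)$ is the infimum of $\limsup_n e_n/n$ over all sequences of $(n,e_n,b_n)$-protocols whose errors tend to $0$.
\end{defi}

\begin{rem}
$(a)$ Here $e$ pairs are spent and $b$ pairs are borrowed. The usual definition has $b=0$, so lower bounds for $E_C(T)$ apply to it as well. By teleportation they also apply to the number of qubits exchanged when classical communication is free.

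$(b)$ Shared randomness and fully separable states can be produced within an LOCC protocol. The set of LOCC channels is convex, but in general it is not closed (see \cite{CLMOW}).
\end{rem}

The question is whether $E_C(T)=0$ forces $d(T)=0$, that is, whether the entanglement cost of channels is faithful. For channels without input, which are just states, this is the theorem of Yang, Horodecki, Horodecki and Synak-Radtke \cite{YHHS}; see also Piani \cite{Pi}. For channels from one party to another it follows from the work of Berta, Brand\~ao, Christandl and Wehner \cite{BBCW}. More generally, the case of states takes care of every $T$ whose Choi state is entangled.

This leaves the \emph{separable} channels, those whose Choi state is fully separable, and the nine-state measurement is one of them. Lower bounds based on entangling power \cite{BBKW} or on partial transposition \cite{BDWW,GS} vanish on all separable channels. The obstructions in \cite{Ben,KKB,CLMO} do distinguish separable from LOCC measurements, but they concern one copy and no entanglement. They leave open the possibility that $o(n)$ Bell pairs, used collectively, serve all $n$ copies at once. We know of no published positive lower bound on the rate, even for the nine states.

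Our approach comes from Haagerup and Musat \cite[Theorem 6.1]{HM}. They showed that a tensor power of a Markov map is at least as far from the factorizable maps as the map itself. The reason is that a factorizable map on a tensor product remains factorizable when compressed to one factor, the other factors being absorbed into the ancilla. Since the class is closed, an obstruction for one copy becomes an asymptotic obstruction.

For LOCC channels the same compression works as long as no entanglement is supplied. Otherwise the compressed protocol inherits all the Bell pairs, and nothing is gained. We therefore do not simply trace out the other factors. We measure some of them, chosen at random, and condition on the results. The remaining factor then feels only a fraction $O(1/n)$ of the entanglement, and this remainder can be removed.

In Section 2 we characterize the Choi states of LOCC channels in terms of martingales. This serves the purpose that the description of factorizable maps by their ancillas serves in \cite{HM}.

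Section 3 contains the compression inequality (Theorem \ref{th:compress}). It states that for every $\Omega\in\cL_n$ and every state $\Theta$ on $H^{\otimes n}$, with one-factor marginals $\Theta_i$,
\[
D(\Theta\|\Omega)\geq c\sum_{i=1}^n d(\Theta_i)^3 .
\]
Here $D$ is the relative entropy, and $c>0$ depends only on the number of parties and the dimensions of one copy.

In Section 4 we answer the question above in the affirmative (Theorem \ref{th:cost}). We show that $E_C(T)$ is at least a constant times $d(T)^3$, and that below this rate the fidelity of a simulation is exponentially small. We also prove that a catalyst cannot be used to implement a channel outside the closure of LOCC.

Section 5 treats measurements in an orthonormal basis, including the example of \cite{Ben}, and records what the method leaves open.

\section{A martingale description of LOCC channels}

The following is a reformulation of the theorem of Schr\"odinger and of Hughston, Jozsa and Wootters \cite{HJW} on the ensembles that can be prepared from a purification. Processes in which only one coordinate moves at a time are the bi-martingales of Aumann and Hart \cite{AH}. We give the short proof.

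\begin{prop}\label{prop:mart}
For a state $J$ on $H$ the following are equivalent:
\begin{enumerate}
\item[$(i)$] $J\in\cL_1$.
\item[$(ii)$] There exist a finite probability space with a filtration $\cF_0\subseteq\dots\subseteq\cF_\tau$, parties $p(1),\dots,p(\tau)$, and for each $q$ a martingale $(a^q_t)_{t=0}^\tau$ of states on $R_q$ and an $\cF_\tau$-measurable state $\alpha^q$ on $R_q\otimes B_q$, such that
\[
a_0^q=\pi_q,\qquad a_t^q=a_{t-1}^q\ \text{ if } p(t)\neq q,\qquad \Tr_{B_q}\alpha^q=a^q_\tau,
\]
and $J=\E(\alpha^1\otimes\dots\otimes\alpha^k)$.
\end{enumerate}
\end{prop}

\begin{proof}
$(i)\Rightarrow(ii)$. Run the protocol on maximally entangled inputs, and let $\cF_t$ be generated by the first $t$ messages. Conditionally on $\cF_t$ the state is a tensor product over the parties, each party being grouped with its reference. In round $t$ only the factor of $p(t)$ changes. Let $a^q_t$ be the conditional state of $R_q$ and let $\alpha^q$ be the final conditional state of $R_q\otimes B_q$. Since instruments on a party's system do not change the average state of its reference, $(a^q_t)$ is a martingale.

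$(ii)\Rightarrow(i)$. We construct a protocol with the following property. After step $t$ the parties know an atom of $\cF_t$, drawn with the correct probability, and the joint state is a tensor product in which party $q$ holds a purification of $a_t^q$. For $t=0$ it suffices to draw an atom of $\cF_0$ in public, because $a_0^q=\pi_q$.

Suppose that $p(t)=q$. Let the current atom split into atoms of $\cF_t$ with conditional probabilities $r_j$, and let $\xi_j$ purify the value of $a_t^q$ on the $j$-th of these. By the martingale property, $\sum_j\sqrt{r_j}\,\xi_j\otimes|j\rangle$ purifies $a^q_{t-1}$. Party $q$ can therefore reach this vector by a local isometry. It then measures $j$ and broadcasts the result. The other parties need not act.

Finally, a purification of $\alpha^q$ also purifies $a_\tau^q$. Party $q$ passes to it by an isometry and discards everything except $B_q$. The Choi state of this protocol is $\E(\alpha^1\otimes\dots\otimes\alpha^k)$.
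\end{proof}

\section{Compression to one tensor factor}

Throughout this section, constants depend only on $k$ and on the dimensions of the spaces $A_q$ and $B_q$. In particular, they depend neither on $n$ nor on the number of rounds.

\begin{theorem}\label{th:compress}
There is a constant $c>0$ such that for all $n\geq1$, all $\Omega\in\cL_n$ and all states $\Theta$ on $H^{\otimes n}$,
\[
D(\Theta\|\Omega)\geq c\sum_{i=1}^n d(\Theta_i)^3 .
\]
\end{theorem}

We shall deduce this from a statement about measurement outcomes. For each $q$, fix a finite POVM on $R_q$ and a finite POVM on $B_q$, each spanning the space of all operators. Let $\ell_q$ be the linear map which sends a state on $R_q$ to its outcome distribution. Let $\cM$ be the corresponding map for the product of all these POVMs on $H$. These maps are injective, so there are constants $K,K'$ with
\begin{equation}\label{eq:K}
d_q\|a\|_\infty\leq K\|\ell_qa\|_2,\qquad \|x\|_1\leq K'\|\cM x\|_1
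\end{equation}
for all self-adjoint $a$ on $R_q$ and $x$ on $H$. For a probability distribution $\nu$ on the outcomes of $\cM$, put
\[
d_\cM(\nu)=\inf_{J\in\cL_1}\|\nu-\cM J\|_1 .
\]

\begin{prop}\label{prop:key}
There is a constant $C$ with the following property. Let $\Omega\in\cL_n$, and let $P$ be any probability distribution on the outcomes of $\cM^{\otimes n}$, with marginals $P_1,\dots,P_n$. Then
\[
\sum_{i=1}^n d_\cM(P_i)^3\leq C\,D(P\|\cM^{\otimes n}\Omega).
\]
\end{prop}

The proof occupies the next three lemmas. Fix an LOCC protocol with $s$ rounds and Choi state $\Omega$. Run it on maximally entangled inputs and then measure with $\cM^{\otimes n}$. We use the following notation:
\begin{itemize}
\item $X_i^q$ is the outcome on the $i$-th copy of $R_q$, and $X^q=(X_1^q,\dots,X^q_n)$;
\item $W^q_i$ is the pair of outcomes on the $i$-th copies of $R_q$ and $B_q$, and $W_i=(W_i^1,\dots,W_i^k)$;
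\item $N_1,\dots,N_s$ are the messages.
\end{itemize}
We prolong the list of messages by
\[
W_1^1,\dots,W_1^k,\ W_2^1,\dots,W_2^k,\ \dots,\ W_n^1,\dots,W_n^k,
\]
and we regard $W_i^q$ as being sent by party $q$. This defines $N_t$ and $p(t)$ for $t\leq s+kn$. With $\tau_i=s+k(i-1)$, the list $N_{\leq\tau_i}$ consists of the original messages and $W_1,\dots,W_{i-1}$.

Let $Q$ be the joint law of all these variables. We may assume that $L=D(P\|\cM^{\otimes n}\Omega)$ is finite. Extend $P$ to the messages by giving them the same conditional law, given $(W_1,\dots,W_n)$, as they have under $Q$. Then $D(P\|Q)=L$.

For a family $S=(S^1,\dots,S^k)$ of subsets of $\{1,\dots,n\}$, write
\[
Z=Z_S=(X^q_j: 1\leq q\leq k,\ j\in S^q).
\]
We say that $S$ \emph{avoids} $i$ if $i$ belongs to none of the sets $S^q$.

\begin{lemma}\label{lem:Q}
Under $Q$ the following hold.
\begin{enumerate}
\item[$(a)$] The variables $X^q_i$ are independent, and $X_i^q$ has law $\mu_q=\ell_q\pi_q$.
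\item[$(b)$] If $p(t)\neq q$, then, given $N_{<t}$, the variable $X^q$ is independent of $(N_t,(X^r)_{r\neq q})$.
\item[$(c)$] If $S$ avoids $i$, then the law of $W_i$ given $(Z,N_{\leq\tau_i})$ is $\cM(\alpha^1\otimes\dots\otimes\alpha^k)$, for certain states $\alpha^q$ on $R_q\otimes B_q$ which are functions of $(Z,N_{\leq\tau_i})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The protocol does not act on the references, so we may measure them first. This gives $(a)$, and party $q$ then receives an input state depending only on $X^q$. For fixed values of the first $t\leq s$ messages, the operation performed so far is a tensor product of $k$ completely positive maps. Only the factor belonging to $p(t)$ is altered in round $t$. Hence
\begin{equation}\label{eq:rect}
Q(X^1=x^1,\dots,X^k=x^k,\ N_{\leq t}=m_{\leq t})=\prod_qg_{q,t}(x^q,m_{\leq t}),
\end{equation}
where $g_{q,t}(x^q,m_{\leq t})=g_{q,t-1}(x^q,m_{<t})$ whenever $p(t)\neq q$.

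Given $N_{\leq s}$, the state on $H^{\otimes n}$ is a tensor product over $q$ of states on $(R_q\otimes B_q)^{\otimes n}$. Thus the vectors $(W^q_1,\dots,W^q_n)$, $1\leq q\leq k$, are conditionally independent. Revealing a coordinate of one of them alters only the corresponding factor, so \eqref{eq:rect} remains true for $t>s$. This proves $(b)$.

In $(c)$ we condition this product state on outcomes of local measurements made on copies other than the $i$-th. The resulting state of the $i$-th copy is again a product over the parties.
\end{proof}

From now on, expectations and mutual informations refer to $P$. We abbreviate
\[
D(U\,|\,V)=\E\,D\big(P(U\in\cdot\,|\,V)\,\big\|\,Q(U\in\cdot\,|\,V)\big).
\]
For $i\notin S^q$ set
\[
\Delta_q(S,i)=D(X^q_i\,|\,Z)+\sum_{t:\,p(t)\neq q}I(N_t:X_i^q\,|\,Z,N_{<t}).
\]
This measures what is revealed about the $i$-th reference of party $q$ other than through that party's own messages. If $S$ avoids $i$, set
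\[
\lambda(S,i)=D(W_i\,|\,Z,N_{\leq\tau_i})+\sum_{q=1}^k\Delta_q(S,i),
\]
and let $\lambda_i$ be the minimum of $\lambda(S,i)$ over all $S$ avoiding $i$.

\begin{lemma}\label{lem:avg}
We have $\sum_{i=1}^n\lambda_i\leq(4k^2+2)L$.
\end{lemma}

\begin{proof}
For every $S$, the chain rule for relative entropy gives
\begin{equation}\label{eq:chain}
\sum_{i=1}^nD(W_i\,|\,Z,N_{\leq\tau_i})\leq L .
\end{equation}
Next fix $q$ and the sets $S^r$, $r\neq q$. Write $Z=(Z',X^q_{S^q})$, where $Z'$ contains the variables of the other parties, and define
\[
f(S^q)=D(X^q_{S^q}\,|\,Z')+\sum_{t:\,p(t)\neq q}I(N_t:X^q_{S^q}\,|\,Z',N_{<t}).
\]
If $p(t)\neq q$, then by Lemma \ref{lem:Q}$(b)$ the $Q$-law of $N_t$ given $(Z,N_{<t})$ does not depend on $X^q_{S^q}$. Therefore
\[
D(N_t\,|\,Z,N_{<t})=I(N_t:X^q_{S^q}\,|\,Z',N_{<t})+D(N_t\,|\,Z',N_{<t}).
\]
The chain rule, applied to $Z',X^q_{S^q},N_1,N_2,\dots$ in this order, now shows that $f(S^q)\leq L$. Moreover $f(\emptyset)=0$, and the chain rules for $D$ and $I$ give
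\begin{equation}\label{eq:incr}
f(S^q\cup\{i\})-f(S^q)=\Delta_q(S,i),\qquad i\notin S^q .
\end{equation}

Let $h=\lceil n/2k\rceil$. Independently for each $q$, choose a size uniformly in $\{0,\dots,h-1\}$ and then a uniformly random set $S^q$ of that size. Choose $i$ uniformly in $\{1,\dots,n\}$, independently of $S$. We denote the average over these choices by $\operatorname{Av}$.

Given its size and the event $i\notin S^q$, the set $S^q\cup\{i\}$ is uniformly distributed. Hence the averages of \eqref{eq:incr} over successive sizes telescope, and
\[
\operatorname{Av}\big(1_{\{i\notin S^q\}}\Delta_q(S,i)\big)\leq\frac Lh\leq\frac{2kL}n .
\]
Let $G$ be the event that $S$ avoids $i$. Summing over $q$ and using \eqref{eq:chain}, we obtain
\[
\operatorname{Av}(1_G\,\lambda(S,i))\leq(2k^2+1)L/n .
\]
For each fixed $i$, the probability of $G$ is at least $1-k(h-1)/n\geq1/2$. So the left-hand side is at least $\frac1{2n}\sum_i\lambda_i$.
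\end{proof}

The next lemma produces a protocol for a single copy. Under $P$, the state of a party's reference also moves when the other parties speak, so Proposition \ref{prop:mart} does not apply directly. We delete those increments, and restore positivity by mixing in a little of the maximally mixed state.

\begin{lemma}\label{lem:extract}
If $S$ avoids $i$, then
\[
d_\cM(P_i)\leq(2+2k+8kK^2)\,\lambda(S,i)^{1/3}.
\]
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(S,i)$, $\tau=\tau_i$ and $\varepsilon=D(W_i\,|\,Z,N_{\leq\tau})$. For $0\leq t\leq\tau$ let $\cF_t$ be generated by $Z$ and $N_{\leq t}$. Let $\alpha^q$ be the states from Lemma \ref{lem:Q}$(c)$. They are defined $P$-almost surely, because $L<\infty$. By Pinsker's inequality,
\begin{equation}\label{eq:pinsker}
\E\big\|P(W_i\in\cdot\,|\,\cF_\tau)-\cM(\alpha^1\otimes\dots\otimes\alpha^k)\big\|_1^2\leq2\varepsilon .
\end{equation}
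In particular,
\begin{equation}\label{eq:target}
\big\|P_i-\cM\,\E(\alpha^1\otimes\dots\otimes\alpha^k)\big\|_1\leq\sqrt{2\lambda}.
\end{equation}

For each $q$ define two $P$-martingales by
\[
a_t^q=\E(\Tr_{B_q}\alpha^q\,|\,\cF_t),\qquad
y_t^q=(a_0^q-\pi_q)+\sum_{\substack{1\leq u\leq t\\ p(u)\neq q}}(a_u^q-a_{u-1}^q).
\]
The first takes values in the states on $R_q$, and the second in the self-adjoint operators of trace zero. We claim that
\begin{equation}\label{eq:small}
\E\|\ell_qy_\tau^q\|_2^2\leq4\lambda .
\end{equation}

To see this, let $v_t=P(X_i^q\in\cdot\,|\,\cF_t)$ and $w_t=v_t-\ell_qa_t^q$. Both are martingales. Taking a marginal in \eqref{eq:pinsker}, and using the orthogonality of martingale increments, we get
\[
\E\|w_0\|_2^2+\sum_{t=1}^\tau\E\|w_t-w_{t-1}\|_2^2=\E\|w_\tau\|_2^2\leq2\varepsilon .
\]
Since $i\notin S^q$, the $Q$-law of $X_i^q$ given $Z$ is $\mu_q$ by Lemma \ref{lem:Q}$(a)$. Pinsker's inequality thus yields
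\[
\E\|v_0-\mu_q\|_2^2\leq2D(X_i^q\,|\,Z),\qquad
\E\|v_t-v_{t-1}\|_2^2\leq2I(N_t:X_i^q\,|\,Z,N_{<t}).
\]
Using orthogonality once more, together with $\ell_qa_t^q=v_t-w_t$, we find
\begin{align*}
\E\|\ell_qy^q_\tau\|_2^2
&=\E\|\ell_qa_0^q-\mu_q\|_2^2+\sum_{t\leq\tau:\,p(t)\neq q}\E\|\ell_q(a_t^q-a_{t-1}^q)\|_2^2\\
&\leq4\Delta_q(S,i)+4\varepsilon\leq4\lambda ,
\end{align*}
which is \eqref{eq:small}.

Fix $0<\eta<1$. Let $\zeta$ be the first time $t\in\{0,\dots,\tau\}$ at which $K\|\ell_qy_t^q\|_2>\eta$ for some $q$, and put $\zeta=\infty$ if there is no such time. By \eqref{eq:small} and Doob's maximal inequality,
\begin{equation}\label{eq:stop}
P(\zeta<\infty)\leq4kK^2\lambda/\eta^2 .
\end{equation}
By \eqref{eq:K} we have $y_t^q\leq\eta\pi_q$ for $t<\zeta$. Define
\[
\hat a_t^q=\pi_q+(1-\eta)\sum_{\substack{1\leq u\leq\min(t,\zeta)\\ p(u)=q}}(a_u^q-a_{u-1}^q).
\]
The event $\{u\leq\zeta\}$ lies in $\cF_{u-1}$. Hence $\hat a^q$ is a martingale of self-adjoint operators of trace one. It starts at $\pi_q$, and it can move at time $t$ only if $p(t)=q$ and $t\leq\zeta$. For all $t\leq\zeta$,
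\begin{equation}\label{eq:hat}
\hat a_t^q=(1-\eta)a_t^q+\big(\eta\pi_q-(1-\eta)y_t^q\big).
\end{equation}
If $p(t)=q$ and $1\leq t\leq\zeta$, then $y_t^q=y_{t-1}^q\leq\eta\pi_q$, so the right-hand side is positive. Thus every $\hat a^q_t$ is a state.

Choose a state $\sigma_q$ on $B_q$, and put
\[
\hat\alpha^q=
\begin{cases}
(1-\eta)\alpha^q+\big(\eta\pi_q-(1-\eta)y_\tau^q\big)\otimes\sigma_q&\text{if }\zeta=\infty,\\[2pt]
\hat a_\tau^q\otimes\sigma_q&\text{otherwise.}
\end{cases}
\]
This is an $\cF_\tau$-measurable state, and $\Tr_{B_q}\hat\alpha^q=\hat a_\tau^q$ by \eqref{eq:hat}. Proposition \ref{prop:mart} therefore gives
\[
\E(\hat\alpha^1\otimes\dots\otimes\hat\alpha^k)\in\cL_1 .
\]
When $\zeta=\infty$, the second summand in $\hat\alpha^q$ is positive and has trace $\eta$, so that $\|\hat\alpha^q-\alpha^q\|_1\leq2\eta$. Combining this with \eqref{eq:target} and \eqref{eq:stop}, we conclude that
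\[
d_\cM(P_i)\leq\sqrt{2\lambda}+2k\eta+8kK^2\lambda/\eta^2 .
\]
If $0<\lambda<1$, take $\eta=\lambda^{1/3}$. If $\lambda=0$, let $\eta\to0$. If $\lambda\geq1$, the assertion follows from $d_\cM(P_i)\leq2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key} and Theorem \ref{th:compress}]
Lemmas \ref{lem:avg} and \ref{lem:extract} give the proposition with
\[
C=(4k^2+2)(2+2k+8kK^2)^3 .
\]
For the theorem take $P=\cM^{\otimes n}\Theta$. Then $D(P\|\cM^{\otimes n}\Omega)\leq D(\Theta\|\Omega)$ by monotonicity of relative entropy, and $d(\Theta_i)\leq K'd_\cM(P_i)$ by \eqref{eq:K}. Thus $c=(CK'^3)^{-1}$ will do.
\end{proof}

\begin{rem}\label{rem:credit}
Conditioning on randomly chosen coordinates, as in Lemma \ref{lem:avg}, belongs to the theory of parallel repetition initiated by Raz \cite{Ra}. The closest precedent is the direct product theorem of Braverman, Rao, Weinstein and Yehudayoff \cite{BRWY}, who showed that a classical protocol conditioned on a not too unlikely event is, on a typical coordinate, close to a true protocol. There a party can sample its next message from the conditional law given its input. This is not available for a quantum input, and Lemma \ref{lem:extract} takes its place. Measuring first and then using the classical chain rule is also the idea behind Piani's lower bound for states \cite{Pi}.
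\end{rem}

\section{On the asymptotic entanglement cost of a channel}

We write $F(\rho,\sigma)=\|\rho^{1/2}\sigma^{1/2}\|_1^2$ for the fidelity. The \emph{Choi state} of an $(n,e,b)$-protocol is that of the channel it implements, the $b$ returned pairs being counted among the outputs.

\begin{theorem}\label{th:cost}
There is a constant $c'>0$, depending only on $k$ and on the dimensions of the spaces $A_q$ and $B_q$, with the following property. For every channel $T$, the Choi state $\Theta$ of any $(n,e,b)$-protocol satisfies
\begin{equation}\label{eq:strong}
F\big(\Theta,\,J(T)^{\otimes n}\otimes\Phi^{\otimes b}\big)\leq2^e\exp\big(-c'n\,d(T)^3\big).
\end{equation}
Consequently $E_C(T)\geq c'd(T)^3/\log2$, and the following are equivalent:
\begin{enumerate}
\item[$(i)$] $E_C(T)=0$.
\item[$(ii)$] $T$ is a limit of LOCC channels.
\end{enumerate}
\end{theorem}

\begin{proof}
Denote the left-hand side of \eqref{eq:strong} by $F$. We may assume that $F>0$. Let $\Theta_0$ be the positive operator on $H^{\otimes n}$ obtained by compressing $\Theta$ to the vector $\Phi^{\otimes b}$ on the returned pairs. Then $\Tr\Theta_0\leq1$ and $F=F(\Theta_0,J(T)^{\otimes n})$.

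We first remove the entanglement from the protocol. At its end, let the two holders of each returned pair apply $u\otimes\bar u$, where $u$ is a uniformly random Pauli matrix, chosen independently for each pair. This dephases the returned pairs in the Bell basis. The new Choi state therefore dominates $\Theta_0\otimes\Phi^{\otimes b}$.

Run the modified protocol $m$ times in succession. Each run uses $n$ fresh inputs, $e$ fresh Bell pairs, and the $b$ pairs returned by the previous run. By complete positivity and induction, the state after $j$ runs dominates $\Theta_0^{\otimes j}\otimes\Phi^{\otimes b}$. In all, $b+me$ Bell pairs are supplied. Replace each of them by the separable state
\[
\tfrac12\big(|00\rangle\langle00|+|11\rangle\langle11|\big)\geq\tfrac12\Phi ,
\]
and discard the pairs returned at the end. This gives $\Omega_m\in\cL_{mn}$ with
\begin{equation}\label{eq:dom}
\Omega_m\geq2^{-b-me}\,\Theta_0^{\otimes m}.
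\end{equation}

Now put $r=\cM^{\otimes n}\Theta_0$, $\nu=\cM J(T)$ and $\gamma=-\log F$. Measurements do not decrease the fidelity, so
\[
z=\sum_w\big(r(w)\,\nu^{\otimes n}(w)\big)^{1/2}\geq F^{1/2}.
\]
The probability distribution $P=z^{-1}(r\,\nu^{\otimes n})^{1/2}$ satisfies
\[
D(P\|r)+D(P\|\nu^{\otimes n})=-2\log z\leq\gamma .
\]
Both terms on the left are nonnegative, since $r$ has total mass at most one. Hence each is at most $\gamma$. By \eqref{eq:dom},
\[
D(P^{\otimes m}\|\cM^{\otimes mn}\Omega_m)\leq m(\gamma+e\log2)+b\log2 .
\]
Apply Proposition \ref{prop:key} to $mn$ copies, divide by $mn$, and let $m\to\infty$. With $x=(\gamma+e\log2)/n$ we obtain
\[
\frac1n\sum_{i=1}^nd_\cM(P_i)^3\leq Cx .
\]
On the other hand, $\sum_iD(P_i\|\nu)\leq D(P\|\nu^{\otimes n})\leq\gamma$, so Pinsker's inequality gives $\frac1n\sum_i\|P_i-\nu\|_1\leq\sqrt{2x}$. By \eqref{eq:K} and the triangle inequality,
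\[
d(T)\leq K'd_\cM(\nu)\leq K'\big((Cx)^{1/3}+\sqrt{2x}\big).
\]
For $x\leq1$ the right-hand side is at most $K'(C^{1/3}+\sqrt2)\,x^{1/3}$, while for $x>1$ we have $d(T)\leq2\leq2x^{1/3}$. In either case $x\geq c'd(T)^3$ for a suitable constant $c'>0$. This is \eqref{eq:strong}.

If the errors of a sequence of protocols tend to $0$, then their fidelities tend to $1$. Hence \eqref{eq:strong} gives the lower bound for $E_C(T)$, and with it $(i)\Rightarrow(ii)$. Conversely, if $(ii)$ holds, choose an LOCC channel $T_n$ within $n^{-2}$ of $T$ in diamond norm. Then $T_n^{\otimes n}$ simulates $T^{\otimes n}$ with error at most $1/n$ and uses no entanglement.
\end{proof}

Inequality \eqref{eq:strong} is preserved under limits of protocols, so it also covers protocols with infinitely many rounds. Since separable channels create no entanglement, the theorem shows that every separable channel outside the closure of LOCC costs entanglement at a positive rate, none of which can be distilled back from it.

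We next allow an arbitrary resource state $\omega$, and look only at the marginals of the simulation. Let $E_R(\omega)$ be the minimum of $D(\omega\|\sigma)$ over all fully separable states $\sigma$.

\begin{cor}\label{cor:resource}
Suppose that an LOCC protocol acts on $n$ inputs and on a $k$-partite state $\omega$. Let $\Theta$ be the Choi state of the resulting channel. Then
\[
c\sum_{i=1}^nd(\Theta_i)^3\leq E_R(\omega).
\]
\end{cor}

\begin{proof}
Replacing $\omega$ by a fully separable state $\sigma$ turns $\Theta$ into some $\Omega\in\cL_n$, and $D(\Theta\|\Omega)\leq D(\omega\|\sigma)$. Now apply Theorem \ref{th:compress}.
\end{proof}

Jonathan and Plenio \cite{JP} showed that a catalyst can enable otherwise impossible transformations of a given entangled state. Nothing of the kind happens for channels, even when the catalyst may become correlated with the output.

\begin{cor}\label{cor:cat}
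Suppose that an LOCC protocol, acting on one input and on a finite dimensional state $\omega$, implements $T$ on the input. Suppose also that it returns the marginal $\omega$ on the second system when the input is maximally mixed. Then $T$ is a limit of LOCC channels.
\end{cor}

\begin{proof}
Run the protocol $n$ times on fresh inputs, reusing the second system. Before each run this system has marginal $\omega$, and it is independent of the new input and its reference. Hence $\Theta_i=J(T)$ for all $i$. Corollary \ref{cor:resource} gives $cn\,d(T)^3\leq E_R(\omega)<\infty$ for every $n$, so $d(T)=0$.
\end{proof}

\section{Examples}

\begin{exam}\label{ex:basis}
Let $\psi_1,\dots,\psi_N$ be an orthonormal basis of $\bigotimes_qA_q$. Let $T$ be the channel which measures in this basis and hands the outcome to the first party. Denote by $p_*$ the supremum of the success probabilities of LOCC protocols which try to identify one uniformly chosen basis vector.

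Consider the projection
\[
\Pi=\sum_j|\bar\psi_j\rangle\langle\bar\psi_j|\otimes|j\rangle\langle j| .
\]
Then $J(T)=\Pi/N$, and the success probability of a protocol with Choi state $J$ is $\Tr(\Pi J)$. It follows that
\[
d(\beta)\geq2\big(\Tr(\Pi\beta)-p_*\big)
\]
for every state $\beta$ on $H$. In particular, $d(T)\geq2(1-p_*)$.

Suppose now that the parties receive $n$ independent, uniformly chosen basis vectors, and that they may use $e$ Bell pairs. The relative entropy of entanglement of these pairs is at most $e\log2$. By Corollary \ref{cor:resource}, the expected fraction of vectors which they identify correctly is at most
\begin{equation}\label{eq:fraction}
p_*+\frac12\Big(\frac{e\log2}{cn}\Big)^{1/3}.
\end{equation}
So a sublinear amount of entanglement gives no asymptotic advantage at all.

For a sequence $\mathbf j$ of labels, let $s_{\mathbf j}$ be the probability that all $n$ guesses are correct on input $\mathbf j$. As the output is classical, the Choi state $\Theta$ is block diagonal with respect to the guess, and
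\[
F(\Theta,J(T)^{\otimes n})^{1/2}=N^{-n}\sum_{\mathbf j}s_{\mathbf j}^{1/2}\geq N^{-n}\sum_{\mathbf j}s_{\mathbf j}.
\]
By \eqref{eq:strong}, the probability of identifying all $n$ vectors is therefore at most
\begin{equation}\label{eq:all}
2^{e/2}\exp\big(-4c'n(1-p_*)^3\big).
\end{equation}
\end{exam}

\begin{exam}\label{ex:domino}
The basis of \cite{Ben} consists, up to normalization, of the vectors
\[
|1\rangle|1\rangle,\quad |0\rangle(|0\rangle\pm|1\rangle),\quad |2\rangle(|1\rangle\pm|2\rangle),\quad
(|1\rangle\pm|2\rangle)|0\rangle,\quad(|0\rangle\pm|1\rangle)|2\rangle .
\]
It was shown there that $p_*<1$; see \cite{CLMO} for another proof with an explicit bound. Hence this measurement has strictly positive entanglement cost. By \eqref{eq:fraction}, any protocol using $o(n)$ Bell pairs misidentifies on average a fixed fraction of the $n$ states.

More generally, Kleinmann, Kampermann and Bru\ss\ \cite{KKB} proved that a complete orthonormal product basis has $p_*=1$ only if it can be distinguished perfectly by a finite LOCC protocol. Thus for every such basis exactly one of two things happens. Either a finite protocol performs the measurement exactly without entanglement, or the measurement costs entanglement at a positive rate.

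For product bases the uniform prior is inessential. Any prior of full support is a mixture of the uniform one, with some weight $\theta>0$, and another prior. Take a protocol for $n$ vectors drawn from the given prior. Declare each position genuine with probability $\theta$, in public. Fill the genuine positions with unknown, uniformly chosen vectors, and the others with publicly known vectors drawn from the second prior, which can be prepared locally. Applying \eqref{eq:all} to the genuine positions and averaging, we see that the original protocol succeeds with probability at most
\[
2^{e/2}\Big(1-\theta+\theta\exp\big(-4c'(1-p_*)^3\big)\Big)^n .
\]
\end{exam}

\begin{rem}
We do not know whether the exponent $3$ in Theorem \ref{th:compress} is optimal. It cannot be replaced by a number smaller than $2$. Indeed, take trivial inputs, $n=1$, and the two-qubit isotropic state with overlap $\frac12+t$ with $\Phi$. Its distance from the separable states is at least $2t$, whereas its relative entropy with respect to the separable isotropic state of overlap $\frac12$ is $O(t^2)$.

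The proof also uses in an essential way that the inputs of the different parties, together with their references, are independent. This is no restriction when a channel is to be simulated on all inputs. However, the argument does not apply to the discrimination of an incomplete family of product vectors, such as an unextendible product basis, when the protocol is only required to work on the members of the family. We leave that problem open.
\end{rem}

\end{document}
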